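\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{url}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\li}{\operatorname{li}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Universality of the error term in the prime number theorem
for almost all progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, on the generalised Riemann hypothesis alone, the
Shanks--R\'enyi problem has a positive answer for almost all races with a
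fixed number of contestants. For all moduli $q$ outside a thin set, and almost
all reduced classes $a_1,\dots,a_r$, the numbers $\pi(x;q,a_i)$ and
$\li(x)/\varphi(q)$ appear in every order on a set of positive lower density.
Nothing is assumed about linear independence of zeros, multiple zeros or
central zeros. We deduce this from a universality theorem: the normalised
error terms approximate any prescribed functions in mean square on $[X,KX]$,
for arbitrarily large~$X$.
\end{abstract}

\section{Introduction}

Let $(a,q)=1$, let $\psi(x;q,a)$ be the sum of the von Mangoldt function
$\Lambda(n)$ over $n\le x$ with $n\equiv a \pmod q$, and let $\pi(x;q,a)$ count
the primes in the same range. Define
\begin{equation}\label{eq:I}
I(X;q,a):=\int_X^{2X}\Big(\psi(x;q,a)-\frac{x}{\varphi(q)}\Big)^2\,dx.
\end{equation}
On the generalised Riemann hypothesis for Dirichlet $L$-functions (GRH), the
method of Cram\'er~\cite{Cramer} gives $I(X;q,a)\ll_q X^2$. For $q=1$, Brent,
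Platt and Trudgian~\cite{BPT} showed on the Riemann hypothesis that $I/X^2$
eventually lies between $1/5374$ and $0.8603$, and they proved that it has no
limit. Behind these results lies the question of which shapes the error term
can take on an interval such as $[X,2X]$. When several progressions are
compared, the most basic form of the question asks in which orders their error
terms can appear.

This is the race problem of Shanks and R\'enyi, a central problem in the
programme of Knapowski and Tur\'an~\cite{KT}. The race between the classes
$a_1,\dots,a_r$ modulo $q$ is called \emph{exhaustive} if each of the $r!$
strict orderings of the numbers $\pi(x;q,a_i)$ occurs for arbitrarily
large~$x$. Rubinstein and Sarnak~\cite{RS} proved that every race is
exhaustive, assuming both GRH and that the non-negative ordinates of the zeros
are linearly independent over $\mathbb{Q}$. Martin and Ng~\cite{MN} reduced the
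second assumption to the existence of sufficiently many ordinates that are
independent of all the others; see also Devin~\cite{Devin}. No independence of
this kind has been established. It is not even known that $\zeta(s)$ has a zero
with irrational ordinate~\cite[\#1]{HKMN}.

Much less has been obtained without an independence hypothesis. On GRH,
Kaczorowski~\cite{K93} proved that the class $1$ is first, and also last, on
sets of positive lower density, and in~\cite{K95} he obtained all orderings of
the functions $\psi(x;5,a)$. For two classes different from $1$, the classical
theorems for a general modulus require that the classes be both squares or both
non-squares, and that no $L(s,\chi)$ have a zero in $(0,1)$.
See~\cite{ABCPNT} for a guide to this literature.

The difference between the two hypotheses has recently become important. In
November 2026 Alp\"oge, with Claude, released a formally verified proof of
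GRH~\cite{AC}; see the account by Banks~\cite{Banks}. We keep GRH in our
statements in order to display the dependence. Granted that theorem, all our
results are unconditional.

Our aim is to dispense with the independence hypothesis for almost all races.
Call a set $\mathcal{E}$ of positive integers \emph{thin} if
\[
\#\{q\in\mathcal{E}: q\le Q\}\ll_A \frac{Q}{\log^A Q}
\quad\text{for every } A>0.
\]
A thin set has density zero among the integers, and also among the primes.

\begin{theorem}\label{th:race}
Assume GRH. There is a thin set $\mathcal{E}$ with the following property. Fix
$r\ge1$ and $\eps>0$, and let $q\to\infty$ outside $\mathcal{E}$. Then, for all
but $o(\varphi(q)^r)$ tuples $(a_1,\dots,a_r)$ of reduced classes modulo $q$,
each of the $(r+1)!$ strict orderings of
\[
\pi(x;q,a_1),\ \dots,\ \pi(x;q,a_r),\ \frac{\li(x)}{\varphi(q)}
\]
holds on a set of $x$ whose lower natural density is positive and whose upper
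natural density exceeds $1-\eps$.
\end{theorem}

Thus almost all races with $r$ contestants are exhaustive. Moreover, in almost
all of them each ordering has positive lower logarithmic density, and none has
a natural density. The case $r=1$ extends Littlewood's theorem on the sign
changes of $\pi(x)-\li(x)$ to almost all progressions.

Theorem~\ref{th:race} follows from an answer to the question about shapes. For
$q\ge3$ put
\begin{equation}\label{eq:E}
E(x;q,a):=\frac{\psi(x;q,a)-x/\varphi(q)}{\sqrt{x\log q/\varphi(q)}}\,.
\end{equation}
For $\ba=(a_1,\dots,a_r)$ and $X\ge1$, let $\bE_X$ be the function
\[
\bE_X(v):=\big(E(vX;q,a_1),\dots,E(vX;q,a_r)\big).
\]
Given $K>1$, we write $\|f\|^2=\int_1^K|f(v)|^2\,dv$, where $|\cdot|$ is the
Euclidean norm.

\begin{theorem}\label{th:univ}
Assume GRH, and let $\mathcal{E}$ be the set in Theorem~$\ref{th:race}$. Fix
$r\ge1$, $K>1$, $\eps>0$ and a square-integrable function
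$f:[1,K]\to\R^r$. Let $q\to\infty$ outside $\mathcal{E}$. Then, for all but
$o(\varphi(q)^r)$ tuples $\ba$ of reduced classes, there is a number $C$ such
that every interval $[Y,CY]$ with $Y\ge1$ contains an $X$ with
\[
\|\bE_X-f\|<\eps.
\]
\end{theorem}

Here $C$ may depend on everything except $Y$. In particular, the
non-convergence found in~\cite{BPT} takes an extreme form in almost all
progressions.

\begin{corollary}\label{cor:I}
Assume GRH, fix $\eps\in(0,1)$, and let $q\to\infty$ outside $\mathcal{E}$. For
all but $o(\varphi(q))$ reduced classes $a$, the ratio
$\varphi(q)I(X;q,a)/(X^2\log q)$ takes every value in $[\eps,1/\eps]$ at
arbitrarily large $X$.
\end{corollary}

The proofs use the principle that a configuration of the sum over zeros which
occurs once must recur. This goes back to Littlewood. Kaczorowski~\cite{K93,
K95, K96} applied it to races, and in \cite[Thm.~4]{BPT} it is used to return to
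$X=1$. The new step is to return instead to $X\asymp\varphi(q)\log q$, where a
progression meets its first primes. At that point we can evaluate the sum over
zeros from the primes. Once $q$ is allowed to vary, the correlations of these
primes are governed by linear forms $a+jq$ in the two variables $a$ and $q$,
which lie within the theory of Green, Tao and Ziegler~\cite{GT,GTZ}. The error
terms therefore begin as independent centred Poisson processes, and the
rescaled paths of such processes come close to every function.

We do not settle the race for any prescribed $q$ and $\ba$, nor the full race
with $r=\varphi(q)$. Nor do we show that the logarithmic densities exist.

In \S\ref{sec:prelim} we collect some lemmas. In \S\ref{sec:first} we construct
$\mathcal{E}$ and obtain the Poisson law. In \S\ref{sec:univ} we prove
Theorem~\ref{th:univ}, and in \S\ref{sec:races} we deduce
Theorem~\ref{th:race} and Corollary~\ref{cor:I}.

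Throughout, $p$ is a prime and $\omega(n)$ is the number of distinct prime
factors of $n$. A \emph{random class} is uniformly distributed among the reduced
classes modulo $q$, and is represented by an integer in $[1,q]$. We write
\[
H=\varphi(q)\log q,\qquad h=H/q.
\]
Since $\varphi(q)\gg q/\log\log q$, we have $h\to\infty$ and
$q/\log q=o(\varphi(q))$ as $q\to\infty$.

\section{Preliminary results}\label{sec:prelim}

For a prime $P$ and $F:\Z/P\Z\to\R$, the Gowers norm is defined by
\[
\|F\|_{U^s}^{2^s}=\frac1{P^{s+1}}\sum_{n,n_1,\dots,n_s\bmod P}\
\prod_{e\in\{0,1\}^s}F(n+e_1n_1+\dots+e_sn_s).
\]
Let $\Lambda_z(n)=\prod_{p<z}(1-1/p)^{-1}$ if $n$ has no prime factor less than
$z$, and let $\Lambda_z(n)=0$ otherwise. Apart from GRH, our one deep input is
the following theorem of Leng~\cite{Leng}. It rests on the inverse theorem of
Leng, Sah and Sawhney~\cite{LSS}, and sharpens a result of Tao and
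Ter\"av\"ainen~\cite{TT}.

\begin{lemma}[Leng]\label{lem:Leng}
Assume GRH. Let $s\ge2$, $A>0$, $N\ge3$ and $z=\exp(\log^{1/10}N)$. If
$P\ge2^sN$ is prime, and $(\Lambda-\Lambda_z)1_{[1,N]}$ is regarded as a
function on $\Z/P\Z$, then
\[
\|(\Lambda-\Lambda_z)1_{[1,N]}\|_{U^s}\ll_{s,A}\log^{-A}N.
\]
\end{lemma}

The theorem is usually stated for the norm $U^s[N]$, which is the left side
divided by $\|1_{[1,N]}\|_{U^s}\le1$. GRH serves here only to remove the
correction to $\Lambda_z$ that would come from a Siegel zero. The remaining
results in this section do not use GRH.

The next lemma is the usual consequence of repeated use of the Cauchy--Schwarz
inequality; see \cite[Thm.~2.3]{GW}.

\begin{lemma}[generalised von Neumann inequality]\label{lem:vN}
Let $P$ be prime, let $m\ge3$, and let $\ell_1,\dots,\ell_m$ be pairwise
linearly independent linear forms on $(\Z/P\Z)^2$. If
$F_1,\dots,F_m:\Z/P\Z\to[-1,1]$, then
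\[
\Big|\sum_{a,q\bmod P}\ \prod_{i=1}^mF_i(\ell_i(a,q))\Big|
\le P^2\min_i\|F_i\|_{U^{m-1}}.
\]
\end{lemma}

For $\bj=(j_1,\dots,j_k)\in\Z^k$, let $\nu_p(\bj)$ be the number of classes
modulo $p$ occupied by the $j_i$, and put
\[
\sigma_p(\bj)=\Big(1-\frac1p\Big)^{-k}\Big(1-\frac{\nu_p(\bj)}p\Big).
\]
A star on a sum over $\bj$ means that the $j_i$ are distinct. We need
Gallagher's average of the singular series~\cite{Gallagher} in a form that
allows arbitrary primes to be omitted.

\begin{lemma}[Gallagher]\label{lem:Gallagher}
Fix $k\ge1$. Uniformly for intervals of integers
$\mathcal{J}_1,\dots,\mathcal{J}_k\subset[1,M]$ and finite sets $\mathcal{P}$ of
primes, we have
\[
\sideset{}{^*}\sum_{j_i\in\mathcal{J}_i}\ \prod_{p\in\mathcal{P}}\sigma_p(\bj)
=\prod_{i=1}^k\#\mathcal{J}_i+o(M^k)\qquad(M\to\infty).
\]
\end{lemma}

\begin{proof}
If $k=1$ then $\sigma_p=1$, so suppose that $k\ge2$. Constants may depend on
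$k$. For some $c>0$ we have $|\sigma_p(\bj)-1|\le c/p$ always, and
$|\sigma_p(\bj)-1|\le c/p^2$ when $p$ divides none of the differences
$j_i-j_l$. Fix $w\ge2$, let $m=\binom k2$, and put
$g(n)=\prod_{p\mid n,\,p>w}(1+c/p)^m$. By the inequality of arithmetic and
geometric means,
\begin{align*}
\Big|\prod_{p\in\mathcal{P},\,p>w}\sigma_p(\bj)-1\Big|
&\le\prod_{p>w}\Big(1+\frac c{p^2}\Big)\prod_{i<l}g(|j_i-j_l|)^{1/m}-1\\
&\ll\frac1w+\sum_{i<l}\big(g(|j_i-j_l|)-1\big).
\end{align*}
Choose $c'$ so that $(1+c/p)^m\le1+c'/p$ for all $p$. Expanding
$\prod_{p\mid n,\,p>w}(1+c'/p)$ as a sum over divisors of $n$ gives
\[
\sum_{n\le M}(g(n)-1)\le M\Big(\prod_{p>w}\Big(1+\frac{c'}{p^2}\Big)-1\Big)
\ll\frac Mw.
\]
Each value of $|j_i-j_l|$ arises from at most $2M^{k-1}$ tuples, and the product
of $\sigma_p(\bj)$ over $p\in\mathcal{P}$, $p\le w$, is $O(\log^kw)$. Hence
discarding the primes $p>w$ changes the sum by $O(M^kw^{-1}\log^kw)$.

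Now $1-\nu_p(\bj)/p$ is the proportion of $n$ modulo $p$ for which no $n+j_i$
vanishes. Its mean over $\bj$ modulo $p$ is $(1-1/p)^k$, so $\sigma_p$ has mean
$1$. By the Chinese remainder theorem, the product over $p\in\mathcal{P}$,
$p\le w$, has period $\prod_{p\le w}p$ in each variable and has mean $1$. Its
starred sum is therefore $\prod_i\#\mathcal{J}_i+O_w(M^{k-1})$. Let
$M\to\infty$ and then $w\to\infty$.
\end{proof}

The next two lemmas are standard, and will be applied to sums over zeros.

\begin{lemma}\label{lem:L2}
For any finite family of real numbers $\gamma$, repetitions being allowed, and
any complex coefficients $c_\gamma$,
\[
\int_1^K\Big|\sum_\gamma c_\gamma v^{i\gamma}\Big|^2dv
\ll_K\sum_{n\in\Z}\Big(\sum_{n\le\gamma<n+1}|c_\gamma|\Big)^2.
\]
\end{lemma}

\begin{proof}
Put $v=e^t$ and $\beta=\min(1/2,1/\log K)$. On $[0,\log K]$ we have
$e^t\le2K(\sin\beta t/\beta t)^2$. The Fourier transform of this majorant is
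$O_K(1)$ and vanishes outside $(-1,1)$. Hence the integral is
$\ll_K\sum_{|\gamma-\gamma'|<1}|c_\gamma c_{\gamma'}|$, and the result follows.
\end{proof}

A set of real numbers is \emph{relatively dense} if it meets every interval of
some fixed length.

\begin{lemma}[Dirichlet--Bohr]\label{lem:Bohr}
Given real $\gamma_1,\dots,\gamma_n$ and $\eta>0$, the set of real $\tau$ with
$\max_l|e^{i\gamma_l\tau}-1|<\eta$ is relatively dense.
\end{lemma}

\begin{proof}
The curve $t\mapsto(e^{i\gamma_1t},\dots,e^{i\gamma_nt})$ is totally bounded.
Thus there is a finite set $S\subset\R$ such that for each $t$ some $s\in S$ has
$\max_l|e^{i\gamma_lt}-e^{i\gamma_ls}|<\eta$. Then $\tau=t-s$ lies in the set.
\end{proof}

Finally, let $\boldsymbol\Pi=(\Pi_1,\dots,\Pi_r)$, where the $\Pi_i(u)$,
$u\ge0$, are independent Poisson processes of rate $1$. For an $\R^r$-valued
function $G$ and an integer $n\ge1$ put
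\begin{equation}\label{eq:Wn}
(W_nG)(v)=\frac{G(nv)-(nv,\dots,nv)}{\sqrt{nv}}\qquad(1\le v\le K).
\end{equation}

\begin{lemma}\label{lem:paths}
If $f:[1,K]\to\R^r$ is square-integrable, then almost surely
$\liminf_{n\to\infty}\|W_n\boldsymbol\Pi-f\|=0$.
\end{lemma}

\begin{proof}
Call the lower limit $\Theta$. Deleting the points of the processes in $[0,m]$
changes $W_n\boldsymbol\Pi$ by $O_K(|\boldsymbol\Pi(m)|n^{-1/2})$ in norm, and
so does not change $\Theta$. By Kolmogorov's zero--one law, $\Theta$ is almost
surely constant.

By the functional central limit theorem (see~\cite{Billingsley}),
$W_n\boldsymbol\Pi$ converges in distribution in $L^2[1,K]$ to
$\mathbf{B}(v)/\sqrt v$, where $\mathbf{B}$ is Brownian motion in $\R^r$. Wiener
measure gives positive mass to every uniform neighbourhood of every continuous
path on $[0,K]$ that starts at the origin. The restrictions of these paths to
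$[1,K]$ are dense in $L^2$. Hence, for each $\eps>0$,
\[
\liminf_{n\to\infty}\mathbb{P}\big(\|W_n\boldsymbol\Pi-f\|<\eps\big)>0.
\]
With positive probability infinitely many of these events occur, and then
$\Theta\le\eps$. The constant value of $\Theta$ is therefore $0$.
\end{proof}

\section{The first primes in a progression}\label{sec:first}

Gallagher~\cite{Gallagher} derived a Poisson law for primes in short intervals
from the prime $k$-tuple conjecture, and Leung~\cite{Leung} gave a conditional
analogue for progressions. For almost all moduli the conjecture can be replaced
by Lemma~\ref{lem:Leng}, as we now verify. The linear forms that occur have
coefficients as large as a power of $\log q$. Asymptotic formulae for such
systems were first obtained by Bienvenu~\cite{Bienvenu}.

\begin{theorem}\label{th:Poisson}
Assume GRH. There is a thin set $\mathcal{E}$ such that, if $q\to\infty$ outside
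$\mathcal{E}$ and $a$ is a random class, then the finite-dimensional
distributions of $u\mapsto\pi(uH;q,a)$ converge to those of a Poisson process of
rate $1$.
\end{theorem}

\begin{proof}
Let $Q$ be a large power of $2$, and put
\[
J=\lfloor\log^2Q\rfloor,\qquad N=2Q(J+1),\qquad z=\exp(\log^{1/10}N).
\]
For $Q<q\le2Q$ and distinct integers $j_1,\dots,j_k\in[1,J]$, define
\[
T(q,\bj)=\sum_{a=1}^q\prod_{i=1}^k\Lambda(a+j_iq),\qquad
T_z(q,\bj)=\sum_{a=1}^q\prod_{i=1}^k\Lambda_z(a+j_iq).
\]
All the arguments lie in $(q,N]$. Let
\[
R_k(q)=\sideset{}{^*}\sum_{1\le j_i\le J}|T(q,\bj)-T_z(q,\bj)|.
\]

First we show that, for all $k\ge1$ and $A>0$,
\begin{equation}\label{eq:Rk}
\sum_{Q<q\le2Q}R_k(q)\ll_{k,A}Q^2\log^{-A}Q.
\end{equation}
Fix $\bj$. Let $\theta(q)$ be the sign of $T(q,\bj)-T_z(q,\bj)$ for
$Q<q\le2Q$, and let $\theta(q)=0$ otherwise. Changing $\Lambda$ to $\Lambda_z$
one factor at a time, we express $\sum_q|T(q,\bj)-T_z(q,\bj)|$ as a sum of $k$
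terms of the form
\begin{equation}\label{eq:term}
\sum_{a,q}\theta(q)\,1_{[1,2Q]}(a)\,1_{[0,2Q]}(q-a)\prod_{i=1}^kF_i(a+j_iq).
\end{equation}
Here each $F_i$ is supported on $[1,N]$ and is $O(\log N)$, and one of them is
$(\Lambda-\Lambda_z)1_{[1,N]}$. Choose a prime $P\in[2^{k+2}N,2^{k+3}N]$.
Because of the cut-offs, \eqref{eq:term} is unchanged if the variables and
functions are taken modulo $P$. The $k+3$ forms $q$, $a$, $q-a$ and $a+j_iq$ are
pairwise independent modulo $P$, since $-1,0,j_1,\dots,j_k$ are distinct modulo
$P$. By Lemmas~\ref{lem:Leng} and~\ref{lem:vN}, with $s=k+2$, the sum
\eqref{eq:term} is $\ll_{k,A'}P^2(\log N)^{k-1-A'}$ for every $A'>0$. Since
$P\ll_kQ\log^2Q$, and there are at most $\log^{2k}Q$ tuples $\bj$, we
obtain~\eqref{eq:Rk}.

By \eqref{eq:Rk}, we can choose integers $\kappa(Q)$ tending to infinity so
slowly that, for large $Q$,
\[
\sum_{Q<q\le2Q}\ \sum_{k\le\kappa(Q)}R_k(q)\le Q^2(\log Q)^{-\kappa(Q)-1}.
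\]
We place $q\in(Q,2Q]$ in $\mathcal{E}$ if $\sum_{k\le\kappa(Q)}R_k(q)>Q/\log Q$.
There are at most $Q(\log Q)^{-\kappa(Q)}$ such $q$, so $\mathcal{E}$ is thin.
From now on $q\to\infty$ outside $\mathcal{E}$, and $Q$ is the power of $2$ with
$Q<q\le2Q$. For each fixed $k$ we then have
\begin{equation}\label{eq:Rsmall}
R_k(q)=o(\varphi(q)).
\end{equation}

Next we evaluate $T_z(q,\bj)$. For each $p<z$ we must remove from $[1,q]$ one
class modulo $p$ if $p\mid q$, and $\nu_p(\bj)$ classes if $p\nmid q$. We claim
that
\begin{equation}\label{eq:sieve}
T_z(q,\bj)=q\prod_{\substack{p<z\\p\mid q}}\Big(1-\frac1p\Big)^{1-k}
\prod_{\substack{p<z\\p\nmid q}}\sigma_p(\bj)
+O_k\big(Qe^{-\sqrt{\log Q}}\big).
\end{equation}
If all classes modulo some $p<z$ are removed, then both $T_z$ and the main term
vanish. Otherwise at most $\min(k,p-1)$ classes are removed for each $p$, and we
apply the fundamental lemma of the sieve \cite[Lem.~6.3]{IK} in dimension $k$
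with level $Q^{1/2}$. The relative error is $O_k(\exp(-\log Q/(2\log z)))$, and
the remainders total at most $\sum_{d\le Q^{1/2}}k^{\omega(d)}\ll_kQ^{2/3}$. The
weight $\prod_{p<z}(1-1/p)^{-k}$ is $O_k(\log^kQ)$, so \eqref{eq:sieve} follows.
Since $q$ has $O(\log q)$ prime factors, the first product in \eqref{eq:sieve}
is $(1+o(1))(q/\varphi(q))^{k-1}$.

Now fix intervals $V_1,\dots,V_k\subset(0,B]$, of lengths $|V_i|$. For large $q$
we have $Bh\le J$. Apply \eqref{eq:Rsmall}, \eqref{eq:sieve} and
Lemma~\ref{lem:Gallagher} with $M=Bh$. Since
$q(q/\varphi(q))^{k-1}h^k=\varphi(q)\log^kq$, we find that
\[
\sideset{}{^*}\sum_{j_i\in hV_i}T(q,\bj)
=\Big(\prod_{i=1}^k|V_i|+o(1)\Big)\varphi(q)\log^kq.
\]
The terms in which some $a+j_iq$ is a proper prime power contribute
$O_k(J^kN^{1/2}\log^kN)$, which is negligible. Every prime in $(q,N]$ has
logarithm $(1+o(1))\log q$. Therefore
\begin{equation}\label{eq:moments}
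\frac1{\varphi(q)}\sideset{}{^*}\sum_{j_i\in hV_i}
\#\{1\le a\le q:\text{ every }a+j_iq\text{ is prime}\}
\longrightarrow\prod_{i=1}^k|V_i|.
\end{equation}
Each $a$ counted here is coprime to $q$, because $a+j_1q$ is a prime exceeding
$q$.

For a random class $a$, let $S(u)$ be the number of integers $1\le j\le uh$ for
which $a+jq$ is prime. On allowing repetitions among the $V_i$, we see from
\eqref{eq:moments} that the joint factorial moments of the increments of $S$
over disjoint intervals converge to those of independent Poisson variables,
whose means are the lengths of the intervals. By the method of moments, the
finite-dimensional distributions of $S$ converge to those of a Poisson process
of rate $1$.

Finally, $S(u)=\pi(uH;q,a)$ unless the class $a$ contains a prime in $[1,q]$ or
in $(uH,uH+q]$. By the Brun--Titchmarsh inequality there are
$O(q/\log q)=o(\varphi(q))$ such primes. This proves the theorem.
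\end{proof}

We shall use the theorem in the following form. Put
\[
\Psi_{q,a}(u)=\frac{\psi(uH;q,a)}{\log q}\,.
\]

\begin{corollary}\label{cor:Psi}
Assume GRH, and fix a positive integer $B$. If $q\to\infty$ outside
$\mathcal{E}$ and $a$ is a random class, then $\Psi_{q,a}$ converges in
distribution in $L^2[0,B]$ to a Poisson process of rate $1$.
\end{corollary}

\begin{proof}
If $G$ is non-negative and non-decreasing, and $m$ is a positive integer, then
\[
\int_0^B\big(G(u)-G(\lfloor mu\rfloor/m)\big)^2du\le\frac{G(B)^2}m\,.
\]
Take $G(u)=\pi(uH;q,a)$. By Theorem~\ref{th:Poisson}, the variables $G(B)$ are
tight, and for fixed $m$ the step function $G(\lfloor mu\rfloor/m)$ converges in
distribution to its Poisson counterpart. On letting $m\to\infty$, it follows
from \cite[Thm.~3.2]{Billingsley} that $G$ converges in distribution in
$L^2[0,B]$ to the Poisson process.

To pass to $\Psi_{q,a}$, note that
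\[
\sum_{(a,q)=1}\ \sup_{u\le B}|\Psi_{q,a}(u)-\pi(uH;q,a)|
\le\sum_{p\le BH}\Big|\frac{\log p}{\log q}-1\Big|+O(\sqrt{BH}).
\]
The primes $p\le q$ contribute $O(q/\log q)$. There are $O_B(\varphi(q))$ other
primes in the sum, and each contributes $O_B(\log\log q/\log q)$. The right side
is thus $o(\varphi(q))$, so the supremum tends to zero in probability.
\end{proof}

\section{Universality of $E(x;q,a)$}\label{sec:univ}

In this section we assume GRH and prove Theorem~\ref{th:univ}, with
$\mathcal{E}$ as in Theorem~\ref{th:Poisson}. We fix $r$, $K$ and $f$.

\subsection{The sum over zeros}

For $\chi$ modulo $q$, let $\rho=\frac12+i\gamma$ run over the nontrivial zeros
of $L(s,\chi^*)$, where $\chi^*$ is the primitive character inducing $\chi$.
Zeros are counted with multiplicity, and $\gamma=0$ is allowed. For real $t$,
define a function of $v\in[1,K]$ by
\begin{equation}\label{eq:Z}
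Z_{t,a}(v)=-\frac1{\sqrt H}\lim_{T\to\infty}\sum_{\chi\bmod q}\overline\chi(a)
\sum_{|\gamma|\le T}\frac{e^{i\gamma t}v^{i\gamma}}\rho\,,
\end{equation}
and write $\bZ_t=(Z_{t,a_1},\dots,Z_{t,a_r})$.

\begin{lemma}\label{lem:recur}
Fix $q$ and $\ba$. The limit in \eqref{eq:Z} exists in $L^2[1,K]$, uniformly in
$t$, and $\|\bZ_t\|$ is bounded. For every real $t_0$ and every $\eps>0$, the
set of $t$ with $\|\bZ_t-\bZ_{t_0}\|<\eps$ is relatively dense.
\end{lemma}

\begin{proof}
Each $L(s,\chi^*)$ has $O(\log(q(|n|+2)))$ zeros with $n\le\gamma<n+1$; see
\cite[Ch.~16]{Davenport}. By Lemma~\ref{lem:L2}, the part of the sum with
$T<|\gamma|\le T'$ has squared norm
\[
\ll_{q,K}\sum_{|n|\ge T-1}\frac{\log^2(|n|+2)}{n^2+1}\,,
\]
uniformly in $t$ and $T'$. This gives the first two assertions. Choose $T$ so
that truncation at $T$ changes every $\bZ_t$ by less than $\eps/3$. If $\eta$ is
small enough, and $|e^{i\gamma(t-t_0)}-1|<\eta$ for the finitely many remaining
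$\gamma$, then the truncated sums at $t$ and $t_0$ differ in norm by less than
$\eps/3$. Now apply Lemma~\ref{lem:Bohr}.
\end{proof}

The next lemma will be used twice: with $q\to\infty$ and $X\asymp H$, and then
with $q$ fixed and $X\to\infty$.

\begin{lemma}\label{lem:explicit}
Uniformly for $q\ge3$ and $X\ge2$,
\[
\frac1{\varphi(q)^r}\sum_{\ba}\|\bE_X-\bZ_{\log X}\|^2
\ll_{r,K}\frac{\log q\,\log^2X}X\,,
\]
where $\ba$ runs over all tuples of reduced classes modulo $q$.
\end{lemma}

\begin{proof}
Let $\psi(x,\chi)=\sum_{n\le x}\Lambda(n)\chi(n)$, and let $\delta_\chi$ be $1$
if $\chi$ is principal and $0$ otherwise. For non-integral $x\ge2$, the explicit
formula \cite[Chs.~17 and 19]{Davenport} gives
\[
\psi(x,\chi^*)-\delta_\chi x
=-\lim_{T\to\infty}\sum_{|\gamma|\le T}\frac{x^\rho}\rho-b(\chi^*)+O(\log x),
\]
where the constant term satisfies
\[
b(\chi^*)=-\sum_{|\gamma|<1}\frac1\rho+O(\log q).
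\]
On GRH we have $|\rho|\ge\frac12$, so $b(\chi^*)\ll\log q$. Also
$\psi(x,\chi)-\psi(x,\chi^*)\ll\log q\log x$. The pointwise limit over $T$ agrees
almost everywhere with the limit in $L^2$. Hence, for almost all $v\in[1,K]$
and with $x=vX$,
\[
E(x;q,a)-Z_{\log X,a}(v)
=\frac1{\sqrt{xH}}\sum_{\chi\bmod q}\overline\chi(a)\mathcal{R}(x,\chi),
\]
where $\mathcal{R}(x,\chi)\ll\log q\log x$ and $\mathcal{R}(x,\chi)$ does not
depend on $a$. By the orthogonality of characters, the mean square of the right
side over reduced $a$ is
\[
\frac1{xH}\sum_{\chi\bmod q}|\mathcal{R}(x,\chi)|^2\ll\frac{\log q\,\log^2x}x\,.
\]
Integrate over $v$ and sum over the $r$ coordinates.
\end{proof}

\subsection{A first approximation}

\begin{lemma}\label{lem:once}
Fix $\eps>0$ and let $q\to\infty$ outside $\mathcal{E}$. For all but
$o(\varphi(q)^r)$ tuples $\ba$, there is a real $t_0$ with
$\|\bZ_{t_0}-f\|<2\eps$.
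\end{lemma}

\begin{proof}
Let $\eta>0$. By Lemma~\ref{lem:paths} there is an integer $n_0$, independent of
$q$, such that the functional
\[
\Phi(G)=\min_{1\le n\le n_0}\|W_nG-f\|
\]
satisfies $\mathbb{P}(\Phi(\boldsymbol\Pi)<\eps)>1-\eta$. Fix an integer
$B\ge Kn_0$. By \eqref{eq:Wn}, $\Phi$ is continuous on $L^2([0,B];\R^r)$.

Let $a_1,\dots,a_r$ be independent random classes. By Corollary~\ref{cor:Psi},
the vector $\boldsymbol\Psi=(\Psi_{q,a_1},\dots,\Psi_{q,a_r})$ converges in
distribution to $\boldsymbol\Pi$ in this space. The set on which $\Phi<\eps$ is
open, so $\Phi(\boldsymbol\Psi)<\eps$ for a proportion at least $1-\eta-o(1)$ of
the tuples.

At $x=uH$, the main term $x/\varphi(q)$ is $u\log q$, and the denominator in
\eqref{eq:E} is $\sqrt u\log q$. We therefore have the exact identity
\[
W_n\boldsymbol\Psi=\bE_{nH}.
\]
By Lemma~\ref{lem:explicit} and Markov's inequality, all but $o(\varphi(q)^r)$
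tuples satisfy $\|\bE_{nH}-\bZ_{\log nH}\|<\eps$ for every $n\le n_0$. Thus, for
a proportion at least $1-\eta-o(1)$ of the tuples, we may take $t_0=\log nH$ for
some $n\le n_0$. The conclusion of the lemma does not involve $\eta$, so we may
let $\eta\to0$.
\end{proof}

\subsection{Recurrence}

\begin{proof}[Proof of Theorem~$\ref{th:univ}$]
Fix $q$, $\ba$ and $t_0$ with $\|\bZ_{t_0}-f\|<2\eps$, as provided by
Lemma~\ref{lem:once}. By Lemma~\ref{lem:recur}, there is an $\ell>0$ such that
every interval of length $\ell$ contains a $t$ with $\|\bZ_t-f\|<3\eps$. Since
$q$ is now fixed, Lemma~\ref{lem:explicit} gives an $X_0\ge2$ such that
$\|\bE_X-\bZ_{\log X}\|<\eps$ for all $X\ge X_0$. Hence, for every $Y\ge1$, the
interval $[X_0Y,e^\ell X_0Y]$ contains an $X$ with $\|\bE_X-f\|<4\eps$. Take
$C=e^\ell X_0$, and replace $\eps$ by $\eps/4$.
\end{proof}

\begin{remark}
Zeros at $s=\frac12$ add a constant to \eqref{eq:Z}, and so bias the race. We
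never have to estimate this constant. It is already included in $\bZ_{t_0}$,
which is evaluated from the primes.
\end{remark}

\begin{remark}
The condition $q\notin\mathcal{E}$ enters only through the conclusion of
Theorem~\ref{th:Poisson}. If that conclusion holds as $q\to\infty$ through all
integers, as the $k$-tuple conjecture predicts, then $\mathcal{E}$ may be taken
to be empty in all our results.
\end{remark}

\section{Races, and non-convergence of $I(X;q,a)/X^2$}\label{sec:races}

We continue to assume GRH.

\subsection{From $\psi$ to $\pi$}

Let $c(q,a)$ be the number of square roots of $a$ modulo $q$, and put
\[
E^\pi(x;q,a)=\frac{\big(\pi(x;q,a)-\li(x)/\varphi(q)\big)\log x}
{\sqrt{x\log q/\varphi(q)}}\,.
\]
The following is essentially \cite[Lem.~2.1]{RS}.

\begin{lemma}\label{lem:pi}
For fixed $q\ge3$ and $(a,q)=1$, we have
\[
E^\pi(x;q,a)=E(x;q,a)-\frac{c(q,a)}{\sqrt H}+o(1)\qquad(x\to\infty).
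\]
\end{lemma}

\begin{proof}
Let $D(x)=\sum_{p\le x,\,p\equiv a\,(q)}\log p-x/\varphi(q)$. Counting squares of
primes by the prime number theorem for progressions, we have
\[
D(x)=\psi(x;q,a)-\frac x{\varphi(q)}-\big(c(q,a)+o(1)\big)\frac{\sqrt x}{\varphi(q)}\,.
\]
By partial summation,
\[
\pi(x;q,a)-\frac{\li(x)}{\varphi(q)}
=\frac{D(x)}{\log x}+\int_2^x\frac{D(y)}{y\log^2y}\,dy+O(1).
\]
Lemmas~\ref{lem:recur} and~\ref{lem:explicit}, with $r=1$ and $K=2$, show that
$\int_Y^{2Y}D(y)^2\,dy\ll_qY^2$ for $Y\ge2$. By the Cauchy--Schwarz inequality on
dyadic intervals, the integral over $[2,x]$ is $O_q(\sqrt x/\log^2x)$. The
result follows.
\end{proof}

\subsection{Every ordering occurs}

\begin{proof}[Proof of Theorem~$\ref{th:race}$]
Since $r$ is fixed, it is enough to treat one ordering. Choose distinct non-zero
integers $f_1,\dots,f_r$ such that $f_1,\dots,f_r,0$ stand in the required
order, and let $f$ be the constant function $(f_1,\dots,f_r)$. Fix
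$K>\max(3,2/\eps)$.

Since $c(q,a)\le2^{\omega(q)+1}=q^{o(1)}$, we may suppose $q$ so large that
$c(q,a)/\sqrt H<\frac18$ for all reduced $a$. Then Lemma~\ref{lem:pi} shows, for
all sufficiently large $x$, that
\[
\max_i|E(x;q,a_i)-f_i|<\tfrac14
\quad\Longrightarrow\quad
\max_i|E^\pi(x;q,a_i)-f_i|<\tfrac12.
\]
The inequality on the right implies that the ordering holds at $x$.

By Theorem~\ref{th:univ}, for all but $o(\varphi(q)^r)$ tuples there is a $C$
such that each interval $[Y,CY]$, $Y\ge1$, contains an $X$ with
$\|\bE_X-f\|<\frac14$. For such an $X$, the set of $v\in[1,K]$ with
$|\bE_X(v)-f|\ge\frac14$ has measure less than $1$. If $X$ is large, the
ordering therefore holds on a subset of $[X,KX]$ of measure at least $(K-2)X$.
Hence its upper density is at least $1-2/K>1-\eps$.

For every large $Y$ we can also choose such an $X$ in $[Y/(KC),Y/K]$. Then
$[X,KX]\subset[1,Y]$, so the lower density of the ordering is at least
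$(K-2)/(KC)>0$.
\end{proof}

\subsection{The mean square}

\begin{proof}[Proof of Corollary~$\ref{cor:I}$]
Take $r=1$ and $K=2$. By \eqref{eq:I} and \eqref{eq:E},
\[
\frac{\varphi(q)I(X;q,a)}{X^2\log q}=\int_1^2vE(vX;q,a)^2\,dv,
\]
which lies between $\|\bE_X\|^2$ and $2\|\bE_X\|^2$. Apply
Theorem~\ref{th:univ} to $f=0$ with tolerance $(\eps/2)^{1/2}$, and to the
constant $f=1+\eps^{-1/2}$ with tolerance $1$. For all but $o(\varphi(q))$
classes $a$, the ratio is less than $\eps$ for arbitrarily large $X$, and is
greater than $1/\eps$ for arbitrarily large $X$. It is continuous in $X$, so it
takes every intermediate value at arbitrarily large $X$.
\end{proof}

\end{document}
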